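\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\Ob}{\overline\Omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Sets of uniqueness on domains of finite type]
{Sets of uniqueness for smooth holomorphic functions on domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\C^n$ be a bounded domain which is strictly pseudoconvex,
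or pseudoconvex of finite type. Given $E\subset\Ob$, put
$u_0=\dist(\cdot,E)$ and
\[
 u_{k+1}(z)=\inf_\phi\Big\{|z-\phi(0)|
 +\exp\int_0^{2\pi}\log u_k(\phi(e^{i\theta}))\,\frac{d\theta}{2\pi}\Big\},
\]
where $\phi$ runs over the analytic discs in $\Omega$. We prove that $E$ is a
set of uniqueness for the holomorphic functions of any given H\"older class,
or of any finite order of smoothness on $\Ob$, if and only if $u_k\to0$. This
is a counterpart in several variables of Carleson's theorem for the unit disc.
We also determine the common zeros of the functions that vanish on $E$, and
show that $n+1$ functions suffice to define them. Already in the ball of
$\C^2$, Carleson's condition along all analytic discs does not decide the
problem.
\end{abstract}

\keywords{Sets of uniqueness, Carleson sets, holomorphic H\"older spaces,
plurisubharmonic functions, domains of finite type}

\maketitle

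\section{Introduction and main results}

\subsection{Sets of uniqueness and hulls}
Let $\Omega\subset\C^n$ be a bounded domain, and let $X$ be a linear space of
functions which are holomorphic in $\Omega$ and continuous on $\Ob$. For a
nonempty set $E\subset\Ob$, let
\[
 \hull_X(E):=\{z\in\Ob: f(z)=0\text{ for every }f\in X\text{ with }f|_E=0\}.
\]
We call $E$ a \emph{set of uniqueness} for $X$ if $\hull_X(E)=\Ob$, that is,
if no nonzero function in $X$ vanishes on $E$. The spaces that concern us are
\[
 \Lambda^\alpha(\Omega):=\mathcal O(\Omega)\cap C^{0,\alpha}(\Ob),
 \quad 0<\alpha\le1,
 \qquad
 A^m(\Omega):=\mathcal O(\Omega)\cap C^m(\Ob),\quad m\ge0.
\]

Two facts are immediate. First, a smaller space has larger hulls. Second,
write $d_E:=\dist(\cdot,E)$. If $f\in\Lambda^\alpha(\Omega)$ vanishes on $E$,
then $\log|f|\le\alpha\log d_E+C$. Hence, for every $z\in\Omega$ with
$f(z)\ne0$,
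\begin{equation}\label{eq:discs}
 \inf_{\phi(0)=z}\int_0^{2\pi}\log d_E(\phi(e^{i\theta}))\,d\theta>-\infty .
\end{equation}
Here and below, $\phi$ runs over the \emph{analytic discs} in $\Omega$, by
which we mean the holomorphic maps from a neighborhood of the closed unit disc
$\overline\D$ into $\Omega$.

\subsection{The problem in the unit disc}
In one variable the answer is classical. A closed subset $E$ of the unit
circle $\T$ fails to be a set of uniqueness for $\Lambda^\alpha(\D)$, or for
$A^m(\D)$ with $m\ge1$, exactly when
\begin{equation}\label{eq:Carleson}
 \int_0^{2\pi}\log d_E(e^{i\theta})\,d\theta>-\infty .
\end{equation}
Necessity was observed by Beurling \cite{Beurling}, and sufficiency is
Carleson's theorem \cite{Carleson}. In particular, the sets of uniqueness do
not depend on $\alpha$ or $m$. Taylor and Williams \cite{TW70} and Novinger
\cite{Novinger} showed that $A^\infty(\D)$ also has the same sets of
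uniqueness. For subsets of $\overline\D$, one adds the Blaschke condition to
\eqref{eq:Carleson}; see \cite{TW71}. The survey \cite{Noell} contains further
references. These constructions rest on outer functions, for which there is no
substitute in higher dimension.

\subsection{The problem in several variables}
The compact subsets of the sphere which are zero sets for the ball algebra are
well understood \cite[Chapter~10]{Rudin}. For smooth functions on strictly
pseudoconvex domains, Chollet \cite{Chollet} and Chaumat and Chollet \cite{CC}
found covering conditions, modeled on \eqref{eq:Carleson}, under which a
boundary set is a zero set. Bruna and Ortega \cite{BO} studied the related
interpolation problem in the ball. In the opposite direction, Pinchuk
\cite{Pinchuk} proved that generic submanifolds of the boundary are sets of
uniqueness.

There is a wide gap between these results. One reason is that a function
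vanishing on $E$ may be forced to vanish on an analytic variety that reaches
far away from $E$. Such a variety can be harmless for bounded functions and
fatal for continuous ones. Indeed, Forstneri\v c \cite{Forstneric} constructed
a properly embedded disc in the unit ball $\B_2\subset\C^2$ with finite area
and with boundary dense in the sphere. By a theorem of Berndtsson
\cite{Berndtsson}, this disc is the zero set of a bounded function.

To our knowledge, no necessary and sufficient condition for uniqueness in
$\Lambda^\alpha$ or $A^m$, $m\ge1$, has been available even in $\B_2$. Nor
has it been known whether the answer depends on $\alpha$ or $m$. We settle
both questions.

\subsection{Iterated Carleson integrals and main results}
We work on \emph{admissible} domains (Definition~\ref{def:admissible}). They
include the bounded strictly pseudoconvex domains with $C^2$ boundary and the
smoothly bounded pseudoconvex domains of finite type, in every dimension.

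For a continuous function $v:\Ob\to[0,\infty)$, define
\[
 Tv(z):=\inf_\phi\Big\{|z-\phi(0)|
 +\exp\int_0^{2\pi}\log v(\phi(e^{i\theta}))\,\frac{d\theta}{2\pi}\Big\},
 \qquad z\in\Ob,
\]
with $\exp(-\infty)=0$. The \emph{iterated Carleson integrals} of $E$ are the
functions $u_k:=T^kd_E$. They decrease to a limit, which we denote by $u_E$.
For a closed set $E\subset\T$, Carleson's theorem says that $E$ is a set of
uniqueness if and only if $u_1\equiv0$.

Let $\mathcal L^\alpha(\Omega)$ be the class of nonnegative functions
$u\in C^{0,\alpha}(\Ob)$ such that $\log u$ is plurisubharmonic in $\Omega$,
together with the zero function. We can now state the characterization.

\begin{thm}\label{thm:main}
Let $\Omega\subset\C^n$ be admissible, let $E\subset\Ob$ be nonempty, let
$0<\alpha\le1$, and let $m\ge1$ be an integer. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $E$ is a set of uniqueness for $\Lambda^\alpha(\Omega)$.
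\item $E$ is a set of uniqueness for $A^m(\Omega)$.
\item No nonzero function in $\mathcal L^\alpha(\Omega)$ vanishes on $E$.
\item $u_E\equiv0$.
\end{enumerate}
More precisely,
\[
 \hull_{\Lambda^\alpha}(E)=\hull_{A^m}(E)=\{z\in\Ob:u_E(z)=0\}.
\]
This set is the zero set of a map $F\in A^m(\Omega)^{n+1}$ such that
\begin{equation}\label{eq:Loj}
 |f|^M\le C|F|\quad\text{on }\Ob
\end{equation}
for every $f$ in the unit ball of $\Lambda^\alpha(\Omega)$ that vanishes on
$E$. The constants $M$ and $C$ depend only on $\Omega$, $\alpha$ and $m$.
\end{thm}

The passage from (iii) to the iteration in (iv) is elementary. The substance
of the theorem is the following result, which takes over the role of
Carleson's outer function.

\begin{thm}\label{thm:construction}
Let $\Omega\subset\C^n$ be admissible, let $0<\alpha\le1$, and let $m\ge1$ be
an integer. There are constants $M,C>0$ with the following property. If
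$u\in\mathcal L^\alpha(\Omega)$ satisfies
\begin{equation}\label{eq:normal}
 u(z)\le1,\qquad |u(z)-u(w)|\le|z-w|^\alpha,\qquad z,w\in\Ob,
\end{equation}
then there is $F\in A^m(\Omega)^{n+1}$ such that, on $\Ob$,
\[
 u^M\le C|F|
 \qquad\text{and}\qquad
 |\partial^\gamma F|\le Cu\quad\text{for }|\gamma|\le m .
\]
\end{thm}

Three natural strengthenings of Theorem~\ref{thm:main} are false. One cannot
stop the iteration at $u_1$, allow $m=\infty$, or replace $\Omega$ by the
bidisc.

\begin{thm}\label{thm:sharp}
\leavevmode
\begin{enumerate}[\rm(a)]
\item There is a compact set $E\subset\partial\B_2$ which satisfies
\eqref{eq:discs} at $z=0$ and has $u_1(0)>0$, but is a set of uniqueness even
for the ball algebra $A^0(\B_2)$.
\item There is a compact set $E\subset\partial\B_2$ which is a set of
uniqueness for $A^\infty(\B_2)$, but not for any $A^m(\B_2)$ with $m<\infty$.
\item There is a compact set $E\subset\partial(\D^2)$ which is a set of
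uniqueness for $A^2(\D^2)$, but not for $A^1(\D^2)$.
\end{enumerate}
\end{thm}

We do not characterize the sets of uniqueness for $A^\infty$ or on the
polydisc.

To prove Theorem~\ref{thm:construction}, we push the boundary of $\Omega$
outwards by a high power of $u$. We then extend $\log u$, up to a bounded
error, as a plurisubharmonic function on the larger domain. Smoothness on
$\Ob$ follows from Cauchy's estimates, so no peak functions or integral kernels
are needed.

Several ingredients have well-known precedents. Gluing by maxima goes back to
Richberg \cite{Richberg}. Bounded weights with large Hessians were constructed
by Catlin \cite{Catlin} and were used to push out the boundary by Cho
\cite{Cho}. The use of the Ohsawa--Takegoshi theorem to compare a weight with
its Bergman kernel is due to Demailly \cite{Demailly}. In the interior of the
domain, this comparison is known to be particularly precise for weights with a
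H\"older exponential; see Boucksom, Favre and Jonsson \cite[Section~5]{BFJ}.
Envelopes defined by analytic discs are familiar from the work of Poletsky
\cite{Poletsky}. The new step is the extension across the boundary at a scale
dictated by $u$, with constants that do not depend on $u$
(Proposition~\ref{prop:extension}).

\section{Preliminaries}

\subsection{Notation and conventions}
We write $B(z,r)$ for a Euclidean ball, $dV$ for Lebesgue measure, and
$\delta(z):=\dist(z,\partial\Omega)$. The norm of $C^{0,\alpha}(\Ob)$ is the
maximum of the supremum norm and the H\"older seminorm. The notation
$A\lesssim B$ stands for $A\le CB$. In Sections~\ref{sec:construction}
and~\ref{sec:main}, such constants depend only on $\Omega$, $\alpha$ and $m$.

If $\partial\Omega$ is of class $C^2$, then the inner distance of $\Omega$ is
comparable to the Euclidean distance. A function with bounded gradient is
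therefore Lipschitz on $\Ob$, and
$A^m(\Omega)\subset\Lambda^\alpha(\Omega)$ for $m\ge1$.

\subsection{Admissible domains}

\begin{defn}\label{def:admissible}
A bounded pseudoconvex domain $\Omega$ with $C^2$ boundary is
\emph{admissible} if there are $\eta\in(0,1]$, $c_0>0$ and a bounded
continuous function $\lambda:\Omega\to\mathbb R$ such that
\begin{equation}\label{eq:lambda}
 dd^c\lambda\ge c_0\,\delta^{-\eta}\,dd^c|z|^2
\end{equation}
in the sense of currents on $\Omega$.
\end{defn}

This condition is standard in the theory of the $\bar\partial$-Neumann
problem; see Straube \cite{Straube}. The next lemma is known, and we recall
the argument.

\begin{lem}\label{lem:admissible}
Bounded strictly pseudoconvex domains with $C^2$ boundary are admissible. So
are smoothly bounded pseudoconvex domains of finite type.
\end{lem}

\begin{proof}
In the first case, take $\lambda=-\sqrt{-\rho}$ and $\eta=1/2$, where $\rho$
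is a defining function which is strictly plurisubharmonic near $\Ob$.

In the second case we use Catlin's theorem \cite[Theorem~9.2]{Catlin}. It
provides $\varepsilon\in(0,1]$, $c>0$, a finite open cover $(U_i)$ of
$\partial\Omega$ and, for all small $\tau>0$, smooth plurisubharmonic
functions $\lambda_{i,\tau}$ on $U_i\cap\Omega$ with
\[
 |\lambda_{i,\tau}|\le1,\qquad
 dd^c\lambda_{i,\tau}\ge c\,\tau^{-2\varepsilon}dd^c|z|^2
 \quad\text{where }\delta<\tau .
\]
Choose real functions $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2\ge1$ near
$\partial\Omega$. The Cauchy--Schwarz inequality gives
\[
 dd^c\big(\chi_i^2e^{\lambda_{i,\tau}}\big)
 \ge\chi_i^2e^{\lambda_{i,\tau}}dd^c\lambda_{i,\tau}-C\,dd^c|z|^2,
\]
with $C$ independent of $\tau$. For a large constant $C'$, the functions
$\mu_\tau:=\sum_i\chi_i^2e^{\lambda_{i,\tau}}+C'|z|^2$ are thus uniformly
bounded and plurisubharmonic on $\Omega$. They satisfy
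$dd^c\mu_\tau\ge c'\tau^{-2\varepsilon}dd^c|z|^2$ where $\delta<\tau$. For
large $j_0$, the function
\[
 \lambda:=|z|^2+\sum_{j\ge j_0}2^{-j\varepsilon}\mu_{2^{-j}}
\]
satisfies \eqref{eq:lambda} with $\eta=\varepsilon$.
\end{proof}

\subsection{Tools for the proofs}
We need three auxiliary results. The first is the Ohsawa--Takegoshi theorem
\cite{OT} for extension from a point, in the form used in
\cite[Section~3]{Demailly}.

\begin{thm}\label{thm:OT}
Let $D\subset\C^n$ be a bounded pseudoconvex domain, let $\varphi$ be
plurisubharmonic on $D$, and let $a\in D$ satisfy $\varphi(a)>-\infty$. There
is $f\in\mathcal O(D)$ with $f(a)=1$ and
\[
 \int_D|f|^2e^{-\varphi}\,dV\le Ce^{-\varphi(a)},
\]
where $C$ depends only on $n$ and on an upper bound for $\diam D$.
\end{thm}

The second is a quantitative form of the familiar fact that $n+1$ generic
members of a linear system without base points have no common zero.

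\begin{lem}\label{lem:Gauss}
Let $W\subset\C^n$ be a bounded open set. Let
$e_1,\dots,e_J\in\mathcal O(W)$, and assume that $S:=(\sum_j|e_j|^2)^{1/2}$
has no zeros. Then there are $\xi_1,\dots,\xi_J\in\C^{n+1}$ such that
$F:=\sum_je_j\xi_j$ satisfies
\[
 \int_W\Big[\Big(\frac{|F|}{S}\Big)^2+\Big(\frac{S}{|F|}\Big)^{2n+1}\Big]dV
 \le C_n\,V(W).
\]
\end{lem}

\begin{proof}
Let the $\xi_j$ be independent standard complex Gaussian vectors. For each
$z\in W$, the vector $F(z)/S(z)$ is then a standard Gaussian vector $\xi$ in
$\C^{n+1}=\mathbb R^{2n+2}$. Since $2n+1<2n+2$, the number
$C_n:=\mathbb E(|\xi|^2+|\xi|^{-2n-1})$ is finite. By Fubini's theorem, the
expectation of the integral is $C_nV(W)$.
\end{proof}

The third identifies the limit of the iterated Carleson integrals.

\begin{lem}\label{lem:envelope}
The functions $u_k$ decrease uniformly to $u_E$. Moreover, $u_E$ is the
largest $1$-Lipschitz function in $\mathcal L^1(\Omega)$ that vanishes on $E$.
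\end{lem}

\begin{proof}
The operator $T$ is monotone. Each $Tv$ is an infimum of nonnegative
$1$-Lipschitz functions, so it is nonnegative and $1$-Lipschitz. Constant
discs show that $Tv\le v$. Hence $u_k$ decreases to a $1$-Lipschitz function
$u_E$ which vanishes on $E$, and the convergence is uniform by Dini's theorem.

For every analytic disc $\phi$ and every $k$,
\[
 \log u_E(\phi(0))\le\log u_{k+1}(\phi(0))
 \le\int_0^{2\pi}\log u_k(\phi(e^{i\theta}))\,\frac{d\theta}{2\pi}.
\]
By monotone convergence, $\log u_E$ satisfies the sub-mean value inequality on
every disc. Thus $u_E\in\mathcal L^1(\Omega)$.

Now let $v\in\mathcal L^1(\Omega)$ be $1$-Lipschitz and vanish on $E$. Then
$v\le d_E$. Also,
\[
 v(z)\le|z-\phi(0)|+v(\phi(0))
 \le|z-\phi(0)|+\exp\int_0^{2\pi}\log v(\phi(e^{i\theta}))\,\frac{d\theta}{2\pi},
\]
so $Tv=v$. Monotonicity gives $v\le u_k$ for every $k$.
\end{proof}

\begin{rem}
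The same proof shows that $u_E$ does not change if only the affine discs
$\phi(\zeta)=a+b\zeta$ are used in the definition of $T$.
\end{rem}

\section{Proof of Theorem~\ref{thm:construction}}\label{sec:construction}

The proof has three parts. We first choose two length scales adapted to $u$.
We then extend $\log u$ to a pseudoconvex neighborhood of $\Ob$. Finally, we
construct $F$, treating separately the cases in which $u$ does not and does
have zeros. The second case is a limit of the first, so it is essential that no
constant depends on $\min u$.

Until Subsection~\ref{sub:case2}, we assume that
$u\in\mathcal L^\alpha(\Omega)$ satisfies \eqref{eq:normal} and has no zeros
on $\Ob$.

\subsection{Two scales}
Extend $u$ to $\C^n$ by the formula
\[
 u(z):=\min\Big\{1,\ \min_{y\in\Ob}\big(u(y)+|z-y|^\alpha\big)\Big\}.
\]
The extension satisfies \eqref{eq:normal} on $\C^n$ and is bounded away from
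zero. Fix $\lambda$ and $\eta$ as in Definition~\ref{def:admissible}. After
adding a constant to $\lambda$ and rescaling both $\lambda$ and $c_0$, we may
assume that
\[
 0\le\lambda\le\tfrac1{100}.
\]
Let $s$ be the signed distance to $\partial\Omega$, positive in $\Omega$. It
is of class $C^2$ near $\partial\Omega$. For $\zeta\in\partial\Omega$, its
gradient $\nu(\zeta)\in\C^n$ is the inner unit normal.

Set $\beta:=3/\eta\ge3$. For a small $\kappa>0$, to be fixed below, define on
$\C^n$
\[
 r:=\kappa\,u^{1/\alpha},\qquad t:=r^\beta,\qquad \sigma:=s/t .
\]
On the scale $r$, the function $u$ is almost constant. The much smaller scale
$t$ is the distance by which the boundary will be moved. Note that
$\Omega=\{\sigma>0\}$.

We write $o(1)$ for a quantity which tends to zero with $\kappa$, uniformly in
$u$ and in all points involved. Thus $r=o(1)$ and $t/r\le\kappa^2=o(1)$. If
$|y-z|\le2r(z)$, then $|u(y)-u(z)|\le(2\kappa)^\alpha u(z)$. Therefore
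\begin{equation}\label{eq:slow}
 \frac{u(y)}{u(z)},\ \ \frac{r(y)}{r(z)},\ \ \frac{t(y)}{t(z)}\ =\ 1+o(1)
 \qquad\text{whenever }|y-z|\le2r(z).
\end{equation}

\subsection{Extension across the boundary}
Put
\[
 U:=\Big\{\sigma>-\frac34\Big\},\qquad
 h(x):=\max\Big\{\frac1{1+x}-\frac13,\ 0\Big\}\quad(x>-1).
\]

\begin{prop}\label{prop:extension}
Let $\kappa$ be sufficiently small, depending only on $\Omega$ and $\alpha$.
Let $g$ be either the zero function or $\log u$. Then there is a continuous
plurisubharmonic function $G$ on $U$ such that
\[
 |G-g-h(\sigma)|\le\tfrac1{25}\quad\text{on }U .
\]
\end{prop}

\begin{proof}
We work in the layer $L:=\{-\frac34<\sigma<5\}$, on which we set
\[
 H:=g+\frac1{1+\sigma}-\frac13 .
\]

\emph{Step 1: local extensions.}
For $\zeta\in\partial\Omega$, let $L_\zeta:=L\cap B(\zeta,r(\zeta))$. For
$z\in L_\zeta$, write
\[
 w:=z+t(\zeta)\nu(\zeta).
\]
The segment $[z,w]$ lies in $B(\zeta,2r(\zeta))$, where the gradient of $s$ is
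$\nu(\zeta)+o(1)$. Hence $s(w)=s(z)+(1+o(1))t(\zeta)$. Since
$s(z)=\sigma(z)t(z)$ and $|\sigma(z)|<5$, it follows from \eqref{eq:slow} that
\begin{equation}\label{eq:depth}
 \frac{s(w)}{t(\zeta)}=1+\sigma(z)+o(1)\in\Big(\frac15,\,7\Big).
\end{equation}
In particular $w\in\Omega$ and $s(w)=\delta(w)$. We may therefore define
\[
 G_\zeta(z):=g(w)+\frac{t(\zeta)}{\delta(w)}-\frac13
 +\lambda(w)-\frac{|z-\zeta|^2}{r(\zeta)^2},\qquad z\in L_\zeta .
\]

We claim that $G_\zeta$ is plurisubharmonic. For fixed $\zeta$, the map
$z\mapsto w$ is a translation. The function $g$ is plurisubharmonic in
$\Omega$. So is $1/\delta=\exp(-\log\delta)$, because $\Omega$ is
pseudoconvex. By \eqref{eq:lambda} and \eqref{eq:depth}, the last two terms of
$G_\zeta$ satisfy
\[
 dd^c\Big(\lambda(w)-\frac{|z-\zeta|^2}{r(\zeta)^2}\Big)
 \ge\Big(\frac{c_0}{7^\eta\,r(\zeta)^3}-\frac1{r(\zeta)^2}\Big)dd^c|z|^2 .
\]
The right side is nonnegative for small $\kappa$, which proves the claim.

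By \eqref{eq:slow}, we have $g(w)=g(z)+o(1)$. Together with \eqref{eq:depth}
and the bound on $\lambda$, this gives, for small $\kappa$,
\begin{equation}\label{eq:local}
 \Big|G_\zeta(z)-H(z)+\frac{|z-\zeta|^2}{r(\zeta)^2}\Big|\le\frac1{50},
 \qquad z\in L_\zeta .
\end{equation}

\emph{Step 2: gluing along the boundary.}
For $z\in L$, set
\[
 G_*(z):=\sup\{G_\zeta(z):\zeta\in\partial\Omega,\ z\in L_\zeta\}.
\]
Let $\zeta$ be a point of $\partial\Omega$ nearest to $z$. Then
$|z-\zeta|\le5t(z)$, so $|z-\zeta|/r(\zeta)=o(1)$ by \eqref{eq:slow}. Thus the
supremum is taken over a nonempty set, and \eqref{eq:local} yields
\begin{equation}\label{eq:Gstar}
 |G_*-H|\le\tfrac1{25}\quad\text{on }L .
\end{equation}
If $z\in L_\zeta$ and $|z-\zeta|\ge r(\zeta)/3$, then
\[
 G_\zeta(z)\le H(z)-\tfrac19+\tfrac1{50}<H(z)-\tfrac1{25}.
\]
Such points $\zeta$ do not affect the supremum.

Fix $z_0\in L$, and consider the compact set
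\[
 Q:=\{\zeta\in\partial\Omega:|z_0-\zeta|\le r(\zeta)/2\}.
\]
Recall that $r$ is bounded away from zero. If $z$ is close enough to $z_0$,
then $z\in L_\zeta$ for all $\zeta\in Q$, while
$|z-\zeta|\ge r(\zeta)/3$ for all $\zeta\in\partial\Omega\setminus Q$. Hence
$G_*=\max_{\zeta\in Q}G_\zeta$ near $z_0$. Since $G_\zeta(z)$ is jointly
continuous in $(z,\zeta)$, the function $G_*$ is continuous and
plurisubharmonic on $L$.

\emph{Step 3: gluing to the interior.}
We compare $G_*$ with $g+\lambda$, which is continuous and plurisubharmonic on
$\{\sigma>0\}$. By \eqref{eq:Gstar},
\[
\begin{aligned}
 G_*&>g+\tfrac16-\tfrac1{25}>g+\lambda&&\text{on }\{0<\sigma<1\},\\
 G_*&<g-\tfrac1{12}+\tfrac1{25}<g+\lambda&&\text{on }\{3<\sigma<5\}.
\end{aligned}
\]
Consequently, the three formulas
\[
 G:=\begin{cases}
 G_*&\text{on }\{-\frac34<\sigma<1\},\\
 \max\{G_*,\,g+\lambda\}&\text{on }\{0<\sigma<5\},\\
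 g+\lambda&\text{on }\{\sigma>3\}
 \end{cases}
\]
agree on the overlaps of these open sets. They define a continuous
plurisubharmonic function on $U$. Since $g+h(\sigma)=\max\{H,g\}$ on $L$ and
$h(\sigma)=0$ for $\sigma>3$, the required estimate follows from
\eqref{eq:Gstar} and the bound on $\lambda$.
\end{proof}

We now fix $\kappa\le1$ so small that Proposition~\ref{prop:extension} holds
and that the ratios in \eqref{eq:slow} lie in $[\frac45,\frac54]$. The two
choices of $g$ produce a domain and a weight.

\begin{prop}\label{prop:domain}
There are a pseudoconvex domain $D$ with $\diam D\le\diam\Omega+1$ and a
plurisubharmonic function $\Phi$ on $D$ such that
\[
 B\big(z,t(z)/5\big)\subset D\quad\text{for all }z\in\Ob,
 \qquad
 |\Phi-\log u|\le2\quad\text{on }D .
\]
\end{prop}

\begin{proof}
Let $\Psi$ and $\Phi$ be the functions given by
Proposition~\ref{prop:extension} for $g=0$ and $g=\log u$, respectively. The
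function $h$ is nonincreasing, with $h(-\frac14)=1$ and
$h(-\frac12)=\frac53$. Hence
\[
 \Big\{\sigma\ge-\frac14\Big\}\subset\Big\{z\in U:\Psi(z)<\frac32\Big\}
 \subset\Big\{\sigma>-\frac12\Big\}.
\]
Let $D$ be the component of the middle set that contains $\Ob$. Its closure is
a compact subset of $U$ and lies within distance $\frac12$ of $\Ob$. Thus
$\Psi=\frac32$ on $\partial D$, and $-\log(\frac32-\Psi)$ is a
plurisubharmonic exhaustion function of $D$. So $D$ is pseudoconvex. On $D$ we
have $0\le h(\sigma)\le\frac53$, which gives the estimate for $\Phi$.

Finally, let $z\in\Ob$ and $|y-z|<t(z)/5$. Then $s(y)>-t(z)/5$ and
$t(y)\ge\frac45t(z)$, so $\sigma(y)\ge-\frac14$. The ball $B(z,t(z)/5)$ is
connected and meets $\Ob$, so it lies in $D$.
\end{proof}

\subsection{Case 1: \texorpdfstring{$u$}{u} has no zeros}
Set
\[
 N:=1+\frac\beta\alpha(2n+m+1),\qquad M:=(2n+1)N .
\]
With this choice, $u^N$ is a constant multiple of $u\,t^{2n+m+1}$.

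\begin{prop}\label{prop:case1}
There is a holomorphic map $F:D\to\C^{n+1}$ such that, on $\Ob$,
\[
 u^M\lesssim|F|
 \qquad\text{and}\qquad
 |\partial^\gamma F|\lesssim u\quad\text{for }|\gamma|\le m+1 .
\]
\end{prop}

\begin{proof}
Let $(e_j)$ be an orthonormal basis of the Hilbert space of functions
$f\in\mathcal O(D)$ with
\[
 \|f\|^2:=\int_D|f|^2e^{-2N\Phi}\,dV<\infty .
\]
The series
\[
 K(y):=\sum_j|e_j(y)|^2=\sup_{\|f\|\le1}|f(y)|^2
\]
converges locally uniformly in $D$. For $z\in\Ob$, put $B_z:=B(z,t(z)/10)$. We
claim that
\begin{equation}\label{eq:kernel}
 u(z)^{2N}\lesssim K(y)\lesssim u(z)^{2N}t(z)^{-2n},\qquad y\in B_z .
\end{equation}
Indeed, $e^{\Phi}$ is comparable to $u(z)$ on $B(z,t(z)/5)$, by
Proposition~\ref{prop:domain} and \eqref{eq:slow}. The lower bound then
follows from Theorem~\ref{thm:OT} with $\varphi=2N\Phi$. The upper bound
follows from the sub-mean value inequality for $|f|^2$ on $B(y,t(z)/10)$.

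The open set $W:=\bigcup_{z\in\Ob}B_z$ is relatively compact in $D$. Choose
$J$ so that $S^2:=\sum_{j\le J}|e_j|^2\ge K/2$ on $W$, and let $F$ be given by
Lemma~\ref{lem:Gauss}. The bound in that lemma does not depend on $J$.
Combining it with \eqref{eq:kernel}, we obtain, for every $z\in\Ob$,
\begin{equation}\label{eq:two}
 \int_{B_z}|F|^2\,dV\lesssim u(z)^{2N}t(z)^{-2n},
 \qquad
 \int_{B_z}|F|^{-2n-1}\,dV\lesssim u(z)^{-M}.
\end{equation}

We begin with the upper bounds. By the first inequality in \eqref{eq:two} and
Cauchy's estimates, for $|\gamma|\le m+1$,
\begin{equation}\label{eq:upper}
 \sup_{B(z,t(z)/20)}|\partial^\gamma F|
 \lesssim u(z)^Nt(z)^{-2n-|\gamma|}
 \lesssim u(z)\,t(z)^{m+1-|\gamma|}.
\end{equation}
Since $t\le1$, this gives $|\partial^\gamma F(z)|\lesssim u(z)$.

We turn to the lower bound. By \eqref{eq:upper}, the first derivatives of $F$
are bounded by a constant on $B(z,t(z)/20)$. For $0<\tau\le t(z)/20$, we thus
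have $|F|\lesssim|F(z)|+\tau$ on $B(z,\tau)$. The second inequality in
\eqref{eq:two} now gives
\[
 u(z)^M\,\tau^{2n}\lesssim\big(|F(z)|+\tau\big)^{2n+1}.
\]
If $F(z)$ were zero, we could divide by $\tau^{2n}$ and let $\tau\to0$ to get
$u(z)=0$. So $F(z)\ne0$. By \eqref{eq:upper} with $\gamma=0$, we also have
$|F(z)|\lesssim t(z)$. We may therefore take $\tau=c|F(z)|$ with a small
constant $c$, and we conclude that $u(z)^M\lesssim|F(z)|$.
\end{proof}

\subsection{Case 2: \texorpdfstring{$u$}{u} has zeros}\label{sub:case2}
Let $u\in\mathcal L^\alpha(\Omega)$ satisfy \eqref{eq:normal}. For
$0<\varepsilon<1$, the function $\max\{u,\varepsilon\}$ belongs to
$\mathcal L^\alpha(\Omega)$, satisfies \eqref{eq:normal}, and has no zeros.
Proposition~\ref{prop:case1} gives maps $F_\varepsilon$, holomorphic near
$\Ob$, such that
\[
 u^M\lesssim|F_\varepsilon|,\qquad
 |\partial^\gamma F_\varepsilon|\lesssim\max\{u,\varepsilon\}
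 \quad(|\gamma|\le m+1)
\]
on $\Ob$, with constants independent of $\varepsilon$. The derivatives of
order at most $m$ are uniformly bounded and uniformly Lipschitz on $\Ob$. By
the Arzel\`a--Ascoli theorem, $F_\varepsilon$ converges in $C^m(\Ob)$ along
some sequence $\varepsilon\to0$. The limit $F\in A^m(\Omega)^{n+1}$ satisfies
the required inequalities. Theorem~\ref{thm:construction} is proved. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We apply Theorem~\ref{thm:construction} twice. The first application shows
that $u_E$ controls every H\"older competitor. The second turns $u_E$ into a
holomorphic map.

\begin{prop}\label{prop:control}
There is $M_1=M_1(\Omega,\alpha)$ such that $v^{M_1}\lesssim u_E$ on $\Ob$ for
every $v\in\mathcal L^\alpha(\Omega)$ which satisfies \eqref{eq:normal} and
vanishes on $E$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:construction} to $v$ with $m=1$. We obtain a map $F_1$
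which vanishes on $E$, has first derivatives bounded by a constant, and
satisfies $v^{M_1}\lesssim|F_1|$. For a suitable constant $C$, the function
$|F_1|/C$ is $1$-Lipschitz and belongs to $\mathcal L^1(\Omega)$. By
Lemma~\ref{lem:envelope}, $|F_1|\le Cu_E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:envelope}, we may apply Theorem~\ref{thm:construction} with
exponent $1$ to $u_E/(1+\diam\Omega)$. This gives $F\in A^m(\Omega)^{n+1}$ and
$M_2=M_2(\Omega,m)$ with
\[
 u_E^{M_2}\lesssim|F|\lesssim u_E .
\]
The zero set of $F$ is $\{u_E=0\}$, which contains $E$. Since
$A^m(\Omega)\subset\Lambda^\alpha(\Omega)$, we get
\[
 \hull_{\Lambda^\alpha}(E)\subset\hull_{A^m}(E)\subset\{u_E=0\}.
\]
Conversely, let $f$ lie in the unit ball of $\Lambda^\alpha(\Omega)$ and
vanish on $E$. Proposition~\ref{prop:control} with $v=|f|$ gives
\[
 |f|^{M_1M_2}\lesssim u_E^{M_2}\lesssim|F| .
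\]
This proves \eqref{eq:Loj} and shows that $f$ vanishes on $\{u_E=0\}$. The
three sets are therefore equal, so (i), (ii) and (iv) are equivalent. Finally,
(iii) implies (iv) because $u_E\in\mathcal L^\alpha(\Omega)$, and (iv) implies
(iii) by Proposition~\ref{prop:control}.
\end{proof}

\begin{rem}
Every space $X$ with $A^m(\Omega)\subset X\subset\Lambda^\alpha(\Omega)$ for
some $m$ and $\alpha$ has the same hulls. This covers, for instance, the
Dirichlet-type and Besov spaces of the ball which embed into a H\"older class.
\end{rem}

Functions in $\mathcal L^\alpha(\Omega)$ are much easier to construct than
holomorphic functions, since they can be glued. As an illustration, local
H\"older equations can be replaced by global equations of any finite
smoothness.

\begin{cor}\label{cor:local}
Let $\Omega$ be admissible, and let $W_1,\dots,W_p$ be open sets covering
$\Ob$. Let $g_j:W_j\cap\Ob\to\C^{k_j}$ be $\alpha$-H\"older and holomorphic in
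$W_j\cap\Omega$. Assume that there is $C_0\ge1$ with $|g_i|\le C_0|g_j|$ on
$W_i\cap W_j\cap\Ob$ for all $i,j$. Then, for every integer $m\ge1$, the set
$\bigcup_j\{g_j=0\}$ is the zero set of a map in $A^m(\Omega)^{n+1}$.
\end{cor}

\begin{proof}
Choose $\chi_j\in C_c^\infty(W_j)$ with $0\le\chi_j\le1$ such that the sets
$\{\chi_j=1\}$ cover $\Ob$. For a large constant $b$, put
\[
 u(z):=e^{b|z|^2}\max\big\{C_0^{\chi_j(z)}|g_j(z)|:z\in W_j\big\},
 \qquad z\in\Ob .
\]
A term with $\chi_j(z)=0$ is dominated by any term with $\chi_i(z)=1$. Near a
given point $z_0$, the maximum may therefore be taken over the fixed set of
indices $j$ with $z_0\in\operatorname{supp}\chi_j$. Choose $b$ so that each
function $b|z|^2+\chi_j\log C_0$ is plurisubharmonic. Then
$u\in\mathcal L^\alpha(\Omega)$, and its zero set is $\bigcup_j\{g_j=0\}$.
Apply Theorem~\ref{thm:construction} to a small multiple of $u$.
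\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

The three examples are independent of each other.

\subsection{Proof of (a): one step does not suffice}
The set $E$ will consist of short arcs on the boundaries of long, thin annuli.
Let $(\omega_k)_{k\ge1}$ be dense in $\T$, and put
\[
 \varepsilon_k:=2^{-k},\qquad a_k:=1-\varepsilon_k,\qquad
 q_k(z):=z_1^2+\omega_k^2z_2^2 .
\]
The set $V_k:=\{z\in\overline{\B}_2:q_k(z)=a_k\}$ is a closed annulus with
boundary in the sphere. It is parametrized by
\[
 \zeta\longmapsto\frac{\sqrt{a_k}}2
 \big(\zeta+\zeta^{-1},\ i\overline{\omega}_k(\zeta-\zeta^{-1})\big),
 \qquad |\zeta|^2+|\zeta|^{-2}\le\frac2{a_k}.
\]
Define
\[
 I_k:=\{z\in V_k:|z|=1,\ |1-z_1|\le\varepsilon_k\},\qquad
 E:=\{(1,0)\}\cup\bigcup_{k\ge1}I_k .
\]
The set $E$ is compact. Each $I_k$ contains an arc of $\partial V_k$ around
the point
$\big(\sqrt{1-\varepsilon_k/2},\ i\overline\omega_k\sqrt{\varepsilon_k/2}\big)$.

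We first check that $E$ is a set of uniqueness. Let $g\in A^0(\B_2)$ vanish on
$E$. Then $g$ vanishes on a boundary arc of $V_k$, and hence on all of $V_k$.
Taking $\zeta=e^{-i\theta}$, we get
\[
 g\big(\sqrt{a_k}\cos\theta,\ \sqrt{a_k}\,\overline\omega_k\sin\theta\big)=0 .
\]
Every tail of $(\omega_k)$ is dense in $\T$. By continuity,
$g(\cos\theta,\omega\sin\theta)=0$ for all real $\theta$ and all
$\omega\in\T$. By the maximum principle in $z_2$, the function $g$ vanishes on
$\B_2\cap\{\operatorname{Im}z_1=0\}$. Thus $g\equiv0$.

Next, consider
\[
 f(z):=(1-z_1)\prod_{k\ge1}\frac{a_k-q_k(z)}{1-a_kq_k(z)},\qquad z\in\B_2 .
\]
Since $|q_k(z)|\le|z|^2$ and $\sum\varepsilon_k<\infty$, the product converges
locally uniformly, each quotient has modulus at most one, and $f(0)>0$. Let
$x\in I_k$ and $d:=|z-x|$. Then
\[
 |q_k(z)-a_k|\le2d,\qquad |1-a_kq_k(z)|\ge\varepsilon_k,\qquad
 |1-z_1|\le d+\varepsilon_k ,
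\]
and so
\[
 |f(z)|\le(d+\varepsilon_k)\min\{1,\,2d/\varepsilon_k\}\le3d .
\]
Also $|f(z)|\le|z-(1,0)|$. Hence $|f|\le3d_E$ on $\B_2$. For every analytic
disc $\phi$, it follows that
\[
 \exp\int_0^{2\pi}\log d_E(\phi(e^{i\theta}))\,\frac{d\theta}{2\pi}
 \ge\frac{|f(\phi(0))|}3 .
\]
This proves \eqref{eq:discs} at the origin. It also gives
$u_1(0)\ge\inf_{a\in\B_2}\big(|a|+|f(a)|/3\big)>0$. \qed

\subsection{Proof of (b): infinite smoothness}
We use a product of the kind introduced by Horowitz \cite{Horowitz},
\[
 P(\zeta):=\prod_{j\ge0}\big(1-2\zeta^{2^j}\big),\qquad\zeta\in\D .
\]
It has $2^j$ zeros of modulus $2^{-2^{-j}}$ for each $j$, so its zeros violate
the Blaschke condition. Moreover,
\[
 |P(\zeta)|\le\prod_{j\ge0}\big(1+|\zeta|^{2^j}\big)^2=(1-|\zeta|)^{-2},
\]
and hence $|P'(\zeta)|\lesssim(1-|\zeta|)^{-3}$. Let $E$ be the closure of
\[
 \{z\in\partial\B_2:|z_1|<1,\ P(z_1)=0\}.
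\]

Since $|z_2|^2\le2(1-|z_1|)$ in $\B_2$, the function $z_2^6P(z_1)$ has bounded
gradient. It is thus a nonzero element of $\Lambda^1(\B_2)$ vanishing on $E$.
By Theorem~\ref{thm:main}, $E$ is not a set of uniqueness for any $A^m(\B_2)$
with $m<\infty$.

Now let $g\in A^\infty(\B_2)$ vanish on $E$. By the maximum principle, $g$
vanishes on the disc $\B_2\cap\{z_1=a\}$ for every zero $a$ of $P$. For each
$k\ge0$, the function $\zeta\mapsto\partial_{z_2}^kg(\zeta,0)$ is bounded on
$\D$ and vanishes at the zeros of $P$. It is therefore identically zero, and
so $g\equiv0$. \qed

\subsection{Proof of (c): the bidisc}
Let
\[
 \psi(\zeta):=\sum_{j\ge1}3^{-j}\zeta^{2^j},\qquad
 E:=\{(\zeta,\psi(\zeta)):\zeta\in\T\}.
\]
Then $\psi\in A^1(\D)$ and $|\psi|\le\frac12$. The function $z_2-\psi(z_1)$
belongs to $A^1(\D^2)$ and vanishes on $E$.

If a lacunary Fourier series $\sum c_je^{i2^j\theta}$ is differentiable at one
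point, then $2^jc_j\to0$; see \cite[Chapter~V, \S1]{Katznelson}. Applied to
the derivative of $\psi(e^{i\theta})$, this shows that $\psi$ is not of class
$C^2$ on any arc of $\T$.

Suppose that a nonzero $g\in A^2(\D^2)$ vanishes on $E$. By Cauchy's formula
in $z_2$, each $g_k:=\partial_{z_2}^kg$ is of class $C^2$ on $\T\times\D$. If
all the $g_k$ vanished on $E$, then $g$ would vanish on $\T\times\D$, and hence
identically. So there is a least $k\ge1$ such that
$g_k(\zeta_0,\psi(\zeta_0))\ne0$ for some $\zeta_0\in\T$. The implicit function
theorem, applied to the equation $g_{k-1}(\zeta,\psi(\zeta))=0$, shows that
$\psi$ is of class $C^2$ on an arc around $\zeta_0$. This contradiction
completes the proof of Theorem~\ref{thm:sharp}. \qed

\end{document}
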